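# Parabolic induction of D-modules from an arbitrary Levi subgroup

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ginzburg showed that parabolic induction of D-modules from a maximal torus of a simply connected semisimple group is given by a simple, flat bimodule. We give explicit formulas for induction and restriction for every Levi subgroup of every connected reductive group. The formulas use one Harish-Chandra bimodule for each cuspidal datum. These bimodules are simple and free. They identify the category of all conjugation-equivariant D-modules on the group with the category of modules over a finite product of algebras $D(Y)^W$.

## 1. Introduction

Let $G$ be a connected complex reductive group. Write $D(X)$ for the algebra of differential operators on a smooth affine variety $X$. Let $\mathcal C_G$ be the abelian category of all strongly conjugation-equivariant $D(G)$-modules, with no holonomicity or finiteness assumption. It is a full subcategory of $D(G)$-mod, closed under subquotients.

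A parabolic subgroup $P=LU$ gives maps $[G/G]\xleftarrow{p}[P/P]\xrightarrow{q}[L/L]$ and functors
$$\operatorname{Ind}_P^G=p_*q^!,\qquad \operatorname{Res}_P^G=q_*p^!.$$
Bezrukavnikov and Yom Din [BY] proved that these are exact. A module is *cuspidal* if it is killed by $\operatorname{Res}_P^G$ for all $P\ne G$.

### 1.1. Previous results

- **Ginzburg** [Gi, Theorem 1.6] takes $G$ simply connected semisimple and $L=T$ a maximal torus. Put $\mathbf N(G)=D(G)/D(G)\operatorname{ad}\mathfrak g$. He proves that induction is $\mathbf N(G)\otimes^{\mathbb L}_{D(T)^W}-$, and that $\mathbf N(G)$ is a simple bimodule, flat over $D(T)^W$. Gannon and Ginzburg [GG] develop this case further.
- **Gunningham** [Gu1] treats D-modules on the *Lie algebra*. He proves a decomposition by cuspidal data, independence of the parabolic, and a Mackey formula. His work uses the Fourier transform. He defers the group case to a sequel, which to my knowledge has not appeared.
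- **Li** [Li] decomposes the category of *character sheaves* on a simple, simply connected group.
- **Bu and Hennecart** [BH] construct a Mackey *filtration* for a large class of smooth stacks.

We treat all $G$, all $L$ and all of $\mathcal C_G$.

### 1.2. The bimodules

We write $C_G$ for centralizers, $N_G$ for normalizers, and $Z^\circ$ for the connected centre. An element $x$ of a connected reductive group $K$ is *isolated* if $Z^\circ(C_K(x_s)^\circ)=Z^\circ(K)$.

A *layer* is a coset $Y=sZ^\circ(K)$, where $K\subset G$ is a Levi subgroup and $s$ is an isolated semisimple element of $K$. It determines $K$. Put
$$H=C_G(Y)=C_K(s),\qquad M=H^\circ,\qquad \mathcal U=\text{the unipotent variety of }M.$$

A *cuspidal datum* is a pair $c=(Y,\mathcal S)$. Here $\mathcal S$ is a simple $H$-equivariant D-module on $\mathcal U$, taken up to isomorphism, that is cuspidal as an object of $\mathcal C_M$. The cuspidal modules on $\mathcal U$ were classified by Lusztig [Lu]. There are finitely many conjugacy classes of cuspidal data.

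Let $N_c\subset G$ be the stabilizer of $c$. The finite group $W_c=N_c/H$ acts faithfully on $Y$. Put
$$A_c=D(Y)^{W_c},\qquad B_c=D(Y)\rtimes W_c.$$

A *normalization* of $c$ consists of a rank one local system $\mathcal L$ of finite order on $Y$ and an $N_c$-equivariant structure on $\mathcal L\boxtimes\mathcal S$. This structure must extend the $H$-structure for which $H$ acts trivially on $\mathcal L$.

Fix a normalization. Let $\widetilde{\mathcal S}$ be the $G$-equivariant module on $G\times^H\mathcal U$ corresponding to $\mathcal S$. Let $Y_{\rm reg}=\{y\in Y: C_G(y)^\circ=M\}$, a dense affine open subset. The map
$$b:Y_{\rm reg}\times(G\times^H\mathcal U)\to G\times Y_{\rm reg},\qquad (y,[g,u])\mapsto(gyug^{-1},y),$$
is affine with finite fibres. So $b_*(\mathcal L\boxtimes\widetilde{\mathcal S})$ is a holonomic module. Let $\mathcal M_c$ be its minimal extension to $G\times Y$.

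The normalization makes $\mathcal M_c$ equivariant for the action of $W_c$ on $Y$. Define
$$\mathbf M_c=\Gamma(G\times Y,\mathcal M_c\otimes\omega_Y),\qquad \mathbf N_c=\mathbf M_c^{W_c}.$$
These are a $(D(G),B_c)$-bimodule and a $(D(G),A_c)$-bimodule. No parabolic subgroup enters their definition.

The cuspidal data of a Levi subgroup $L$ are the data of $G$ with $K\subset L$. A normalization for $G$ restricts to one for $L$. We write $W_c^L\subset W_c$, $A_c^L\supset A_c$, $B_c^L\subset B_c$ and $\mathbf N_c^L$ for the resulting objects.

### 1.3. Results

**Theorem A.** *Let $G$ be any connected complex reductive group.*

1. *Every cuspidal datum has a normalization. If $[G,G]$ is simply connected, one can take $\mathcal L$ trivial.*

2. *The module $\mathcal M_c$ is simple. The bimodule $\mathbf N_c$ is simple, and is free as a right $A_c$-module. It is projective in $\mathcal C_G$, and $\operatorname{End}_{D(G)}(\mathbf N_c)^{\rm op}=A_c$.*

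3. *With $c$ running over representatives of the $G$-conjugacy classes of cuspidal data, the functor*
$$\prod_c A_c\text{-mod}\longrightarrow\mathcal C_G,\qquad (X_c)\mapsto\bigoplus_c\mathbf N_c\otimes_{A_c}X_c,$$
*is an equivalence.*

4. *For every parabolic $P=LU$, there are natural isomorphisms*
$$\operatorname{Ind}_P^GF\cong\bigoplus_c\mathbf N_c\otimes_{A_c}\operatorname{Hom}_{D(L)}(\mathbf N_c^L,F)\qquad(F\in\mathcal C_L),$$
$$\operatorname{Res}_P^GE\cong\bigoplus_c\mathbf N_c^L\otimes_{A_c}\operatorname{Hom}_{D(G)}(\mathbf N_c,E)\qquad(E\in\mathcal C_G).$$
*Here $c$ runs over representatives of the $L$-conjugacy classes of cuspidal data of $L$.*

5. *Let $c=(Y,\mathcal S)$, let $P$ have Levi factor $K$, and let $\iota:[(Y\times\mathcal U)/H]\to[K/K]$ be multiplication. As functors from the derived category of $D(Y)$-modules to that of $D(G)$-modules,*
$$\operatorname{Ind}_P^G\iota_*\big((-\otimes\mathcal L)\boxtimes\mathcal S\big)\cong\mathbf N_c\otimes^{\mathbb L}_{A_c}-.$$

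We write ${}^gF$ for the transport of $F$ under conjugation by $g$.

**Corollary B.** *The functors between $\mathcal C_L$ and $\mathcal C_G$ are canonically independent of $P$ and are biadjoint. They preserve semisimplicity and finite length. For Levi subgroups $L,L'\supset T$,*
$$\operatorname{Res}^G_{L'}\operatorname{Ind}^G_LF\cong\bigoplus_{w\in W_{L'}\backslash W/W_L}\operatorname{Ind}^{L'}_{L'\cap{}^wL}\operatorname{Res}^{{}^wL}_{L'\cap{}^wL}{}^wF.$$

**Corollary C.** *Suppose $[G,G]$ is simply connected. Normalize the datum $c_0=(T,\mathbb C)$ by the sign character of $W$. Then $\mathbf N^L_{c_0}\cong\mathbf N(L)$ for every standard Levi subgroup $L$. If $F$ is generated by $F^L$ and $E$ is generated by $E^G$, then*
$$\operatorname{Ind}_L^GF\cong\mathbf N(G)\otimes_{D(T)^W}F^L,\qquad \operatorname{Res}_L^GE\cong\mathbf N(L)\otimes_{D(T)^W}E^G.$$
*For $G=GL_n$ these formulas hold for all $F$ and $E$.*

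Thus Ginzburg's theorem is contained in the case $c=c_0$ of parts 2 and 5.

As an example, take $G=SL_n$. By Lusztig's classification, the data have $M=S(GL_d^m)$ with $dm=n$. There are $d$ choices of $Y$ and $\varphi(d)$ choices of $\mathcal S$. If $T_m$ is a maximal torus of $SL_m$, then
$$\mathcal C_{SL_n}\simeq\prod_{dm=n}\big(D(T_m)^{S_m}\text{-mod}\big)^{d\varphi(d)}.$$
Ginzburg's bimodule accounts for the factor $d=1$.

Part 4 concerns the abelian categories. Between equivariant derived categories, induction depends on $P$ already for Lie algebras [Gu2].

### 1.4. Inputs and method

We use base change, the projection formula and Kashiwara's equivalence for D-modules on quotient stacks [DG1]. We also use the following published results.

**(I1)** The functors $\operatorname{Ind}_P^G$ and $\operatorname{Res}_P^G$ are t-exact. The functor $\operatorname{Ind}_P^G$ has right adjoint $\operatorname{Res}_P^G$ and left adjoint $\operatorname{Res}_{P^-}^G$, where $P^-$ is the opposite parabolic. See [BY, Theorems 4.4 and 5.4] and [DG2].

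**(I2)** The category of equivariant D-modules on the unipotent variety of a connected reductive group is semisimple. This is part of the generalized Springer correspondence [Lu], in the form stated in [Li, Theorem 1.1] and in the introduction of [Gu1]. It extends from coherent modules to all modules by taking unions.

**(I3)** Over a simple noetherian ring, a countably generated projective module that is not finitely generated is free [Ba].

**(I4)** If $[G,G]$ is simply connected, centralizers of semisimple elements are connected [St].

Corollary C also uses the Levasseur–Stafford theorem, recalled in §8.

Reduction to cuspidal objects is the strategy of [Lu] and [Gu1], and the geometry in Propositions 6 and 8 follows [Lu, §§2–4]. There are two new ingredients. Proposition 3 shows that natural transformations between the relevant functors extend uniquely from the regular locus. Section 6 removes the 2-cocycles that could twist the algebras $B_c$.

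## 2. The regular locus

Let $M\subset G$ be any connected reductive subgroup of maximal rank. Put
$$\delta_{G,M}(m)=\det(1-\operatorname{Ad}m\mid\mathfrak g/\mathfrak m),\qquad M_{\rm reg}=\{\delta_{G,M}\neq0\}.$$
Then $m\in M_{\rm reg}$ if and only if $C_G(m_s)^\circ\subset M$. The map $\pi:[M_{\rm reg}/M]\to[G/G]$ is affine. It is étale, as one sees by differentiating conjugation.

A cocharacter $\lambda$ of $M$ defines parabolic subgroups $P=LU\subset G$ and $P_M=L_MU_M\subset M$.

**Lemma 1.** *Let $\Omega\subset L_M\cap M_{\rm reg}$ be open and $L_M$-stable. Then $[\Omega/L_M]\to[L/L]$ is étale. The base change of $q$ along it is $[\Omega U_M/P_M]\to[\Omega/L_M]$.*

*Proof.* The first claim holds because $\mathfrak l/\mathfrak l_M$ is an $L_M$-submodule of $\mathfrak g/\mathfrak m$.

For the second, we may take $\Omega=L_M\cap M_{\rm reg}$. The base change is $[\Omega U/L_MU]$. It therefore suffices to show that the conjugation map
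$$U\times^{U_M}\Omega U_M\longrightarrow\Omega U$$
is an isomorphism.

Both sides are smooth affine varieties of the same dimension, and $\lambda$ contracts both onto $\Omega$. The map is étale along $\Omega$, since $1-\operatorname{Ad}l$ is invertible on $\mathfrak u/\mathfrak u_M$ for $l\in\Omega$. So it identifies all infinitesimal neighbourhoods of $\Omega$.

The two coordinate rings are nonnegatively graded, and the $n$th power of the ideal of $\Omega$ lies in degrees at least $n$. Hence the map is an isomorphism in each degree. ∎

Taking $M=L$, we see that $q$ is an isomorphism over $L_{\rm reg}$. Consequently
$$(\operatorname{Res}_P^GE)|_{L_{\rm reg}}=\pi^*E.\tag{2.1}$$

## 3. An extension principle

Fix a Levi subgroup $L=C_G(\lambda)$, with parabolic $LU$, and put $\delta=\delta_{G,L}$. Translation by the central cocharacter $\lambda$ gives a $\mathbb Z$-grading on $D(L)$. It is the eigenspace decomposition of $[\partial,-]$ for a bi-invariant vector field $\partial$.

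Write $\mathfrak g/\mathfrak l=\mathfrak u\oplus\mathfrak u^-$ and expand $\delta(\lambda(t)l)$ in powers of $t$. This shows that
$$\text{the top homogeneous component of }\delta\text{ is the invertible function }\pm\det(\operatorname{Ad}l\mid\mathfrak u).\tag{3.1}$$
In particular, every coset of $Z^\circ(L)$ meets $L_{\rm reg}$. This justifies the density of $Y_{\rm reg}=Y\cap K_{\rm reg}$ in §1.2.

For a finite-dimensional representation $V$ of $L$, put $Q_V=D(L)\otimes_{U(\mathfrak l)}V$, using $\operatorname{ad}:\mathfrak l\to D(L)$. Then
$$\operatorname{Hom}_{\mathcal C_L}(Q_V,F)=\operatorname{Hom}_L(V,F)=:F_V.$$
So the $Q_V$ form a family of projective generators of $\mathcal C_L$. Each $F_V$ is a module over $D(L)^L$.

**Lemma 2.**

(a) *Projective objects of $\mathcal C_L$ have no $\delta$-torsion.*

(b) *A $D(L)^L$-module annihilated by some $\delta^k$ is zero.*

*Proof.* (a) Since $\operatorname{ad}\mathfrak l$ has degree zero, $Q_V$ is a graded module. By (3.1), multiplication by $\delta$ on it is injective. Every projective is a summand of a direct sum of such modules.

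(b) The annihilator is a two-sided ideal of $D(L)^L$, so it is stable under $[\partial,-]$. It therefore contains every homogeneous component of $\delta^k$. The top component is a unit. ∎

The use of $[\partial,-]$ in (b) is modelled on the lemma on finite morphisms in [Gi, §3].

Call a functor between abelian categories *good* if it has a left adjoint and an exact right adjoint. A good functor is exact, and both it and its left adjoint preserve projectives. Equivalences, inclusions of direct factors, and the functors in (I1) are good. So are composites and finite direct sums of good functors.

**Proposition 3.** *Let $\mathcal A$ have enough projectives, and let $R,R':\mathcal A\to\mathcal C_L$ be good. Every natural transformation $R|_{L_{\rm reg}}\to R'|_{L_{\rm reg}}$ extends uniquely to a natural transformation $R\to R'$.*

*In particular, $R=0$ if $R|_{L_{\rm reg}}=0$, and a transformation $R\to R'$ is invertible if its restriction is.*

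*Proof.* View the given transformation as $\phi:R\to R'[\delta^{-1}]$. Natural transformations between right exact functors extend uniquely from the subcategory of projectives. For projective $E$, Lemma 2(a) gives $R'E\subset R'E[\delta^{-1}]$. This proves uniqueness. For existence it suffices to show that $\phi_E(RE)\subset R'E$ for projective $E$.

Fix $V$. Let $S$ be the left adjoint of $R$. The functor $E\mapsto(RE)_V$ is represented by the projective object $Q=SQ_V$. Let $\eta\in(RQ)_V$ be the universal element. Since $V$ is finite-dimensional, there is a $k$ with
$$\delta^k\phi_Q(\eta)\in(R'Q)_V.$$

Every element of $(RE)_V$ has the form $R(f)\eta$ for some $f:Q\to E$. By naturality, this same $\delta^k$ annihilates the entire image of
$$(RE)_V\longrightarrow\big(R'E[\delta^{-1}]/R'E\big)_V.$$
That image is a $D(L)^L$-module, so it is zero by Lemma 2(b). As $V$ was arbitrary, $\phi_E(RE)\subset R'E$. ∎

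**Proposition 4.** *The functor $\operatorname{Res}_P^G:\mathcal C_G\to\mathcal C_L$ is canonically independent of $P$. The resulting functors $\operatorname{Res}_L^G$ and $\operatorname{Ind}_L^G$ are biadjoint. For Levi subgroups $K\subset L$ and $g\in G$, there are canonical isomorphisms*
$$\operatorname{Res}^L_K\operatorname{Res}^G_L\cong\operatorname{Res}^G_K,\qquad {}^g\!\operatorname{Res}^G_L\cong\operatorname{Res}^G_{gLg^{-1}}.$$
*They are compatible with each other and with multiplication in $G$. In particular, the $L$-equivariant structure on $\operatorname{Res}^G_LE$ extends canonically to $N_G(L)$.*

*Proof.* By (2.1), in each case both functors become the same étale pullback on the regular locus. For transitivity, note that $\delta_{G,K}=\delta_{L,K}\cdot\delta_{G,L}|_K$.

Proposition 3 extends these identifications. Its uniqueness statement extends all identities between them, including agreement with the given equivariant structure for $g\in L$. Biadjointness now follows from (I1). ∎

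## 4. Reduction to cuspidal modules

Let $K_{\rm iso}\subset K$ be the set of isolated elements. The isolated elements of a maximal torus form finitely many cosets of $Z^\circ(K)$, since only finitely many connected centralizers contain that torus. Hence $K_{\rm iso}$ is closed.

**Lemma 5.** *A cuspidal object of $\mathcal C_K$ is supported on $K_{\rm iso}$.*

*Proof.* Suppose $x$ is not isolated. Then $L=C_K(Z^\circ(C_K(x_s)^\circ))$ is a proper Levi subgroup of $K$. It contains $C_K(x_s)^\circ$, which contains $x$. Thus $\delta_{K,L}(x)\neq0$. By (2.1), the module vanishes on the open image of $\pi$, which contains $x$. ∎

For a Levi subgroup $K\subset G$, let $\mathcal B_K$ be the category of $N_G(K)$-equivariant $D(K)$-modules that are cuspidal in $\mathcal C_K$. The forgetful functor $\mathcal B_K\to\mathcal C_K^{\rm cusp}$ has the left adjoint
$$\operatorname{Av}F=\bigoplus_{n\in N_G(K)/K}{}^nF.$$
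By averaging over this finite group, each $F\in\mathcal B_K$ is a direct summand of $\operatorname{Av}F$.

**Proposition 6.** *Assume that $\mathcal C_K^{\rm cusp}$ is a direct factor of $\mathcal C_K$, and let $F\in\mathcal C_K^{\rm cusp}$.*

(a) *$\operatorname{Res}_L^G\operatorname{Ind}_K^GF=0$ unless $L$ contains a conjugate of $K$.*

(b) *The $N_G(K)$-equivariant map $\operatorname{Av}F\to\operatorname{Res}_K^G\operatorname{Ind}_K^GF$ induced by the unit of adjunction is an isomorphism.*

*Proof.* The functors of $F$ involved are good. So we may check both claims on the regular locus and use (2.1).

Choose $P=KU$. Then $\operatorname{Ind}_K^GF$ is the direct image of $q^!F$ from
$$\widetilde G=\{(x,gP):g^{-1}xg\in P\}.$$
By Lemma 5, $q^!F$ is supported on the closed subset $\Sigma$ where $g^{-1}xg\in K_{\rm iso}U$.

Let $(x,gP)\in\Sigma$ with $x\in L_{\rm reg}$. Choose $g$ in its coset so that $s=g^{-1}x_sg$ lies in $K$. Then $s$ is isolated in $K$, and
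$$C_K(s)^\circ\subset C_G(s)^\circ\subset g^{-1}Lg.$$
Thus $g^{-1}Z^\circ(L)g$ centralizes $C_K(s)^\circ$, which has maximal rank. It therefore lies in $Z^\circ(C_K(s)^\circ)=Z^\circ(K)$. Taking centralizers gives $K\subset g^{-1}Lg$. By base change, this proves (a).

If $L=K$, the same argument shows that $g\in N_G(K)$. So the preimage of $\Sigma$ in $K_{\rm reg}\times_G\widetilde G$ lies in the union of the disjoint sections
$$\sigma_n:x\mapsto(x,nP),\qquad n\in N_G(K)/K.$$
These sections are closed. They are also open, because $\widetilde G\to G$ is étale along them by Lemma 1. Base change gives
$$\pi^*\operatorname{Ind}_K^GF=\bigoplus_n{}^nF|_{K_{\rm reg}},$$
and $N_G(K)$ permutes the summands by left translation of $n$.

Over $K_{\rm reg}$ the map $q$ is an isomorphism. There the unit is induced by the diagonal of $\widetilde G\times_G\widetilde G$, which is $\sigma_1$. So it is the inclusion of the summand $n=1$. This proves (b). ∎

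**Theorem 7.** *The category $\mathcal C_G^{\rm cusp}$ is a direct factor of $\mathcal C_G$. Let $\Phi_K(E)$ be the cuspidal component of $\operatorname{Res}_K^GE$. Then*
$$(\Phi_K):\mathcal C_G\longrightarrow\prod_K\mathcal B_K$$
*is an equivalence, where $K$ runs over the Levi subgroups up to conjugacy.*

*Proof.* We use induction on $\dim G$. The exact functor $\Phi'=(\Phi_K)_{K\ne G}$ is defined by the inductive hypothesis. Its kernel is $\mathcal C_G^{\rm cusp}$. Indeed, if $K$ is minimal with $\operatorname{Res}^G_KE\ne0$, that restriction is cuspidal by transitivity.

Let $F$ and $F'$ be cuspidal on proper Levi subgroups $K$ and $L$. Biadjointness gives
$$\operatorname{Hom}(F',\operatorname{Res}_L^G\operatorname{Ind}_K^GF)=\operatorname{Hom}(\operatorname{Res}_K^G\operatorname{Ind}_L^GF',F).$$
By Proposition 6(a), applied to both sides, this vanishes unless $K$ and $L$ are conjugate. Together with 6(b), this shows that $\Phi'\operatorname{Ind}_K^GF=\operatorname{Av}F\in\mathcal B_K$.

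Let $\mathcal I$ be the full subcategory of direct summands of finite sums of such objects $\operatorname{Ind}_K^GF$. For $I\in\mathcal I$ and any $E$, the map
$$\operatorname{Hom}(I,E)\longrightarrow\operatorname{Hom}(\Phi'I,\Phi'E)\tag{4.1}$$
is bijective. To see this, take $I=\operatorname{Ind}_K^GF$. By 6(b), the target is $\operatorname{Hom}(F,\operatorname{Res}_K^GE)$, and the map is the adjunction bijection.

So $\Phi'$ is fully faithful on $\mathcal I$. Every object of $\mathcal B_K$ is a summand of some $\operatorname{Av}F$. Hence $\Phi'$ restricts to an equivalence $\mathcal I\simeq\prod_{K\ne G}\mathcal B_K$.

For cuspidal $C\in\mathcal C_G$ and $I\in\mathcal I$, the two exact adjunctions give
$$\operatorname{Hom}(I,C)=\operatorname{Hom}(C,I)=\operatorname{Ext}^1_{\mathcal C_G}(C,I)=0.\tag{4.2}$$

Given $E$, choose $I\in\mathcal I$ with $\Phi'I\cong\Phi'E$. By (4.1), this isomorphism lifts to a map $I\to E$. Its kernel and cokernel are cuspidal. By (4.2), the map is injective and split. Thus $\mathcal C_G=\mathcal I\times\mathcal C_G^{\rm cusp}$. ∎

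## 5. Cuspidal modules

Fix a layer $Y=sZ^\circ(K)$, with $H$, $M$ and $\mathcal U$ as in §1.2. Let $X_Y\subset K$ be the closed set of elements whose semisimple part is $K$-conjugate into $Y$. Then $K_{\rm iso}$ is the finite disjoint union of the sets $X_Y$, over the $K$-classes of such layers.

The multiplication map $Y\times[M,M]\to M$ is a finite étale cover. It identifies $Y\times\mathcal U$ with $Y\mathcal U$.

**Proposition 8.** *Conjugation gives an isomorphism $K\times^{N_K(Y)}Y\mathcal U\cong X_Y$. Thus objects $E\in\mathcal C_K$ supported on $X_Y$ correspond to $N_K(Y)$-equivariant D-modules $F$ on $Y\mathcal U$. The object $E$ is cuspidal if and only if $F$ is cuspidal in $\mathcal C_M$.*

*Proof.* The set $M\cap X_Y$ is the preimage of finitely many closed $Z^\circ(K)$-orbits in $M/\!/M$. One of them has preimage $Y\mathcal U$. Remove the preimages of the others from $\{\delta_{K,M}\ne0\}$. This leaves an $N_K(Y)$-stable open set $O$, pulled back from $M/\!/M$, with $O\cap X_Y=Y\mathcal U$.

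The map $K\times^{N_K(Y)}O\to K$ is étale. Over $X_Y$ it is bijective, by the Jordan decomposition and the following two facts:

- for $y\in Y$, the unipotent elements of $C_K(y)$ lie in $M$;
- an element of $K$ carrying one point of $Y$ into $Y$ normalizes $Y$.

A bijective étale map is an isomorphism. This proves the first two claims, with $F|_O$ the pullback of $E$.

Let $\lambda$ be a cocharacter of $M$, defining $P=LU\subset K$. It is central in $M$ exactly when it is central in $K$, because $Z^\circ(M)=Z^\circ(K)$. Put $\Omega=O\cap L_M$, so that $\Omega U_M\subset O$. Lemma 1 and base change give
$$(\operatorname{Res}_P^KE)|_\Omega\cong(\operatorname{Res}_{P_M}^MF)|_\Omega,\tag{5.1}$$
where the left side denotes étale pullback.

The module $\operatorname{Res}_{P_M}^MF$ is supported on $L_M\cap Y\mathcal U\subset\Omega$. So if $E$ is cuspidal, then $F$ is cuspidal.

Conversely, let $\lambda$ be a noncentral cocharacter of $K$, and suppose $\operatorname{Res}_P^KE$ has a nonzero stalk at $l\in L$. Then $l\in X_Y$. After conjugating $l$ and $\lambda$, we may assume $l\in Y\mathcal U$. Since $\lambda$ commutes with $l_s$, it is a cocharacter of $M$, and $l\in\Omega$. By (5.1), $F$ is not cuspidal. ∎

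In the next statement we assume that normalizations exist. This is proved independently in §6.

**Proposition 9.** *Normalizations determine an equivalence $\mathcal B_K\simeq\prod_cB_c\text{-mod}$, where $c$ runs over the $N_G(K)$-classes of cuspidal data with Levi subgroup $K$.*

*Proof.* By Lemma 5 and Proposition 8, $\mathcal B_K$ is a product over the $N_G(K)$-classes of layers $Y$. The factor for $Y$ consists of the $N_G(Y)$-equivariant modules $F$ on $Y\times\mathcal U$ that are cuspidal for $M$.

The group $H$ acts trivially on $Y$. By (I2) and averaging over $H/M$, the category of $H$-equivariant modules on $\mathcal U$ is semisimple. Its simple objects are holonomic, so they have only scalar endomorphisms. Taking isotypic components for the second factor gives a canonical decomposition
$$F=\bigoplus_{\mathcal S}\mathcal F_{\mathcal S}\boxtimes\mathcal S,\qquad \mathcal F_{\mathcal S}=\operatorname{Hom}(\mathcal S,F)\in D(Y)\text{-mod}.$$

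Since $Y$ is central in $M$, parabolic restriction for $M$ acts only on the second factor. So $F$ is cuspidal exactly when only cuspidal $\mathcal S$ occur.

The group $N_G(Y)$ permutes the summands. An equivariant object thus amounts to one $N_c$-equivariant $\mathcal S$-isotypic module for each orbit of data $c=(Y,\mathcal S)$.

The functor $\mathcal F\mapsto(\mathcal F\otimes\mathcal L)\boxtimes\mathcal S$ is an equivalence from $D(Y)$-modules to $H$-equivariant $\mathcal S$-isotypic modules. The normalization makes it commute with the action of $W_c=N_c/H$. Passing to equivariant objects gives $B_c$-mod. ∎

## 6. Normalizations exist

We prove Theorem A(1). Let $c=(Y,\mathcal S)$, and choose a simple $M$-equivariant summand $\mathcal S_0$ of $\mathcal S$. Let $N_0$ be the stabilizer of its isomorphism class in $N_G(Y)$, and put $H_0=H\cap N_0$.

**Step 1: the $M$-equivariant structure on $\mathcal S_0$ extends to $N_0$.**

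The module $\mathcal S_0$ is the minimal extension of an irreducible local system $\mathcal E$ on a unipotent class. The centre $Z(M)$ acts on $\mathcal E$ by a character $\chi$.

Fix a pinning of $M$, with maximal torus $T$, and let $J$ be its stabilizer in $N_0$. Then
$$N_0=MJ,\qquad M\cap J=Z(M),\qquad J\subset N_G(T),$$
and $J$ preserves $\chi$.

Let $\Theta$ be the group of pinned automorphisms of $M_{\rm ad}$ that preserve the unipotent class and the isomorphism class of $\mathcal E$. Write $\mathcal E=\boxtimes\,\mathcal E_i$ over the simple factors of $M_{\rm ad}$. Grouping isomorphic factors with isomorphic local systems gives
$$\Theta=\prod_i\Theta_i\wr S_{n_i},\qquad \Theta_i\subset S_3.$$
Every subgroup of $S_3$ has $H^2(\Theta_i,\mathbb C^\times)=0$. So $\mathcal E_i$ can be made $\Theta_i$-equivariant. Permuting tensor factors then makes $\mathcal E$ equivariant for $\Theta$.

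Through $J\to\Theta$ we obtain a $J$-equivariant structure in which $Z(M)$ acts trivially. It combines with the $M$-structure into an $(M\rtimes J)$-structure, because equivariant structures for the connected group $M$ are unique.

We next extend $\chi$ to a character of $J$. The characters of $T$ that restrict to $\chi$ form a coset of the root lattice of $M$. This coset contains a unique minimal $M$-dominant weight $\mu$, its minuscule representative. By uniqueness, $J$ fixes $\mu$.

Since $T$ is also a maximal torus of $G$, there is an irreducible representation of $G$ with extremal weight $\mu$. Its $\mu$-weight space is a line, and $J$ preserves it. The character $\widetilde\chi$ of $J$ on this line extends $\chi$.

Twist the $J$-structure on $\mathcal E$ by $\widetilde\chi$. The two actions of $Z(M)$ now agree. Hence the $(M\rtimes J)$-structure descends to $N_0$.

If $[G,G]$ is simply connected, then $H=M$, by (I4) applied to a point of $Y_{\rm reg}$. In that case we are done, with $\mathcal L$ trivial.

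**Step 2: the general case.**

Choose a central isogeny $G'\to G$, with kernel $\Gamma$, such that $[G',G']$ is simply connected. The group $G$ acts on $G'$ by conjugation.

Take $y\in Y_{\rm reg}$ and a lift $y'\in G'$. By (I4), the homomorphism $H\to\Gamma$, $h\mapsto h(y')y'^{-1}$, has kernel $M$. Thus $H/M$ embeds in $\Gamma$ and is abelian. By Clifford theory,
$$\mathcal S\cong\operatorname{ind}_{H_0}^H(\mathcal S_0\otimes\psi)$$
for a character $\psi$ of $H_0/M$. Here $\mathcal S_0$ carries the structure from Step 1.

Each character of $\Gamma$ defines a $G$-equivariant rank one local system on $G$, through the cover $G'\to G$. Since $\psi$ extends to $\Gamma$, we can choose one for which $H_0$ acts on the fibre at $y$ by $\psi$. Let $\mathcal L$ be its restriction to $Y$. As $Y$ is connected, $H_0$ acts by $\psi$ on every fibre of $\mathcal L$.

Now $\mathcal L\boxtimes\mathcal S_0$ is $N_0$-equivariant. Induce it from $N_0$ to $HN_0$. As an $H$-equivariant module, the result is $\mathcal L\boxtimes\mathcal S$, with trivial action on the first factor.

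Finally, $N_c\subset HN_0$, since $H$ is transitive on the isomorphism classes of simple $M$-summands of $\mathcal S$. Restricting the structure to $N_c$ gives a normalization. ∎

## 7. Proof of Theorem A(2)–(5)

Fix a normalized datum $c$. Write $A=A_c$, $B=B_c$ and $e=|W_c|^{-1}\sum_{w\in W_c}w$.

We first recall a standard fact. The $D(Y)$-bimodules $D(Y)w$ are simple. They are pairwise nonisomorphic, being supported on distinct graphs in $Y\times Y$. So every nonzero $D(Y)$-subbimodule of $B$ contains some $w$.

It follows that $B$ is simple as a $(B,D(Y))$-bimodule, and hence as a ring. Therefore $B$ is Morita equivalent to $eBe=A$, which is simple and noetherian. For every $B$-module $\mathcal F$,
$$\mathcal F\cong D(Y)\otimes_A\mathcal F^{W_c}.\tag{7.1}$$

Theorem 7 and Proposition 9 give an equivalence
$$\mathcal C_G\simeq\prod_cB_c\text{-mod}.\tag{7.2}$$
Let $\Phi_c$ be the projection onto the factor $c$, and $\Psi_c$ its inclusion. Explicitly, the $\mathcal S$-isotypic part of $\Phi_K(E)$ along $Y\mathcal U$ is $(\Phi_c(E)\otimes\mathcal L)\boxtimes\mathcal S$. Any representative of the conjugacy class of $c$ may be used.

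The functor $\Psi_c$ is exact and commutes with direct sums. So $\Psi_c=\mathbf M'\otimes_B-$, where $\mathbf M'=\Psi_c(B)$.

### 7.1. Identification of the kernel

We show that $\mathbf M'\cong\mathbf M_c$.

The $(D(G),D(Y))$-subbimodules of $\mathbf M'$ correspond under (7.2) to the $(B,D(Y))$-subbimodules of $B$. So $\mathbf M'$ is a simple D-module on $G\times Y$.

Put $B_{\rm reg}=D(Y_{\rm reg})\rtimes W_c$, and let $\mathcal F$ be a $B_{\rm reg}$-module. On the corresponding object $F\in\mathcal B_K$, the function $\delta_{G,K}$ acts invertibly. By (2.1),
$$\operatorname{Hom}(E,\Psi_c\mathcal F)=\operatorname{Hom}_{N_G(K)}(\operatorname{Res}_K^GE,F)=\operatorname{Hom}_{N_G(K)}(\pi^*E,F|_{K_{\rm reg}}).$$
Thus $\Psi_c\mathcal F$ is the direct image of $F|_{K_{\rm reg}}$ under the affine étale map $[K_{\rm reg}/N_G(K)]\to[G/G]$.

By the construction in Proposition 9, this is the direct image of $(\mathcal F\otimes\mathcal L)\boxtimes\mathcal S$ from $[(Y_{\rm reg}\times\mathcal U)/N_c]$. Let $\mathbf M_{c,\rm reg}$ be the restriction of $\mathbf M_c$ to $G\times Y_{\rm reg}$. The projection formula for $b$ gives, naturally in $\mathcal F$,
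$$\Psi_c\mathcal F\cong\Big((\operatorname{pr}_G\circ b)_*\big((\mathcal F\otimes\mathcal L)\boxtimes\widetilde{\mathcal S}\big)\Big)^{W_c}\cong\mathbf M_{c,\rm reg}\otimes^{\mathbb L}_{B_{\rm reg}}\mathcal F.$$

Take $\mathcal F=B_{\rm reg}$. We find that the restriction of $\mathbf M'$ to $G\times Y_{\rm reg}$ is nonzero and is $W_c$-equivariantly isomorphic to $\mathbf M_{c,\rm reg}$. Being simple, $\mathbf M'$ is the minimal extension of this restriction.

Hence $\mathbf M'\cong\mathbf M_c$, the module $\mathcal M_c$ is simple, and $\mathbf N_c=\Psi_c(Be)$. By (7.1),
$$\Psi_c\mathcal F=\mathbf N_c\otimes_A\mathcal F^{W_c},\qquad \operatorname{Hom}_{D(G)}(\mathbf N_c,E)=\Phi_c(E)^{W_c}.\tag{7.3}$$
With (7.2), this proves part 3.

### 7.2. Part 2

Under the equivalence of part 3, $\mathbf N_c$ corresponds to the regular module $A$. So it is projective, with $\operatorname{End}^{\rm op}=A$. Its subbimodules correspond to two-sided ideals of $A$, so it is simple.

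It remains to prove freeness. Let $V$ be an irreducible representation of $G$. The functor $\operatorname{Hom}(Q_V,-)$ is exact and commutes with direct sums. So the $c$-component of $Q_V$ corresponds to a finitely generated projective $A$-module $P_V$. As right $A$-modules,
$$\mathbf N_c=\bigoplus_VV\otimes\operatorname{Hom}_G(V,\mathbf N_c)=\bigoplus_VV\otimes\operatorname{Hom}_A(P_V,A).$$
Thus $\mathbf N_c$ is countably generated and projective.

If $G$ is a torus, then $\mathbf N_c=A$. Otherwise, we claim that infinitely many summands are nonzero. If not, $U(\mathfrak g)$ would act on $\mathbf N_c$ through a finite-dimensional quotient. The simple algebra $D(G)$ acts faithfully, so the image of $U(\mathfrak g)$ in $D(G)$ would be finite-dimensional. But the powers of a nonzero vector field $\operatorname{ad}\xi$ are linearly independent.

Hence $\mathbf N_c$ is not finitely generated over $A$. It is free by (I3).

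### 7.3. Part 4

Let $c$ be a cuspidal datum of $L$. By Proposition 4, the isomorphism $\operatorname{Res}^L_K\operatorname{Res}^G_LE\cong\operatorname{Res}^G_KE$ is $N_L(K)$-equivariant. Therefore
$$\Phi_c^L(\operatorname{Res}_L^GE)=\Phi_c(E)|_{B_c^L}.\tag{7.4}$$
By (7.1), the $W_c^L$-invariants of this module are $A_c^L\otimes_{A_c}\Phi_c(E)^{W_c}$. Applying (7.3) for $L$ and for $G$ gives the formula for restriction.

Taking left adjoints in (7.4) gives
$$\operatorname{Ind}_L^G\Psi_c^L(\mathcal F)\cong\Psi_c(B_c\otimes_{B_c^L}\mathcal F)\cong\mathbf N_c\otimes_{A_c}\mathcal F^{W_c^L}.\tag{7.5}$$
By (7.3), this is the formula for induction.

### 7.4. Part 5

By Proposition 8, $\iota$ is a finite étale map followed by a closed embedding. For a $D(Y)$-module $\mathcal F$, the description in Proposition 9 gives
$$\iota_*\big((\mathcal F\otimes\mathcal L)\boxtimes\mathcal S\big)=\Psi^K_c(B_c^K\otimes_{D(Y)}\mathcal F).$$
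So (7.5) proves the formula for modules.

Both derived functors are continuous dg functors. Each is therefore given by tensoring with its value on $D(Y)$. These two values are bimodules concentrated in degree zero, and we have just identified them. This completes the proof of Theorem A. ∎

## 8. Proofs of the corollaries

**Proof of Corollary B.** Independence of $P$ and biadjointness are in Proposition 4.

By the theorems of Clifford and Maschke, a $B_c$-module is semisimple, or of finite length, exactly when it is so over $D(Y)$. Hence (7.4) and (7.5) show that both functors preserve these properties.

For the Mackey formula, use Theorem 7 and Proposition 4 to view an object of $\mathcal C_G$ as a $G$-equivariant family $(\Phi_K(E))_K$, indexed by all Levi subgroups. Restriction to $L$ retains the members with $K\subset L$, together with their $L$-equivariance. Its adjoint is therefore given by
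$$\Phi_K(\operatorname{Ind}_L^GF)=\bigoplus_{gL\in G/L,\ K\subset{}^gL}\Phi_K^{{}^gL}({}^gF).\tag{8.1}$$
The sum is finite, since a maximal torus has finitely many fixed points on $G/L$.

For $K\subset L'$, group the terms by $L'$-orbits on $G/L$. The orbits that occur are those for which $L'\cap{}^gL$ contains a maximal torus. They are indexed by $W_{L'}\backslash W/W_L$.

The orbit of $wL$ is $L'/(L'\cap{}^wL)$. By (8.1) for $L'$, its contribution is $\Phi_K^{L'}$ of the $w$-term of the Mackey formula. This identification is $L'$-equivariant as $K$ varies. Theorem 7 for $L'$ finishes the proof. ∎

**Proof of Corollary C.** Choose $\rho\in X^*(T)$ pairing to $1$ with every simple coroot. For a standard Levi subgroup $L$, the function
$$\Delta=e^\rho\prod_{\alpha\in R_+(L)}(e^{-\alpha}-1)$$
is $W_L$-anti-invariant. For $u\in D(L)^L$, let $u_T\in D(T_{\rm reg})$ be its action on class functions, where the regular locus is taken in $L$.

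The theorem of Harish-Chandra, Wallach and Levasseur–Stafford says that $u\mapsto\Delta u_T\Delta^{-1}$ induces an isomorphism
$$\operatorname{End}(\mathbf N(L))^{\rm op}=\mathbf N(L)^L\xrightarrow{\ \sim\ }D(T)^{W_L}.$$
See [LS], and [Gi, §1.1] for simply connected semisimple groups. The present case follows by passing to the finite cover $[L,L]\times Z^\circ(L)$ and conjugating by a $W_L$-invariant character.

The module $\mathbf N(L)=Q_{\mathbb C}$ is projective. By Lemma 2(a) and (2.1),
$$X:=\operatorname{Res}^L_T\mathbf N(L)\subset\pi^*\mathbf N(L)=D(T_{\rm reg}).$$
Here $W_L$ acts naturally, and $u$ acts by right multiplication by $u_T$.

The endomorphism ring of $\mathbf N(L)$ is a domain, so $\mathbf N(L)$ lies in a single factor of (7.2). Since $X\neq0$, this factor is $c_0$. Thus $X$ is a nonzero finitely generated projective module over the simple ring $D(T)\rtimes W_L$. It is therefore a progenerator, and so is finitely generated over its endomorphism ring $D(T)^{W_L}$.

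The subbimodule $X'=D(T)\Delta$ is also finitely generated on the right. Both $X$ and $X'$ localize to $D(T_{\rm reg})$. Hence a single power of $\delta_{L,T}$ annihilates both $(X+X')/X$ and $(X+X')/X'$. By Lemma 2(b), $X=X'$.

With the sign normalization, it follows that $\Phi^L_{c_0}(\mathbf N(L))\cong D(T)$, with its natural actions of $W_L$ and $D(T)^{W_L}$. Hence $\mathbf N(L)\cong\mathbf N^L_{c_0}$ as bimodules.

Since $\operatorname{Hom}(\mathbf N(L),F)=F^L$, the factor $c_0$ consists of the modules generated by their invariants. The formulas now follow from Theorem A(4).

For $GL_n$, each $M$ is a product of general linear groups. Its unipotent variety carries no nonzero cuspidal module unless $M$ is a torus [Lu]. So $c_0$ is the only datum up to conjugacy, for $GL_n$ and for each of its Levi subgroups. ∎

## References

- [Ba] H. Bass, *Big projective modules are free*, Illinois J. Math. 7 (1963), 24–31.
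- [BH] C. Bu and L. Hennecart, *Mackey formulas for smooth stacks*, arXiv:2610.29970.
- [BY] R. Bezrukavnikov and A. Yom Din, *On parabolic restriction of perverse sheaves*, Publ. RIMS 57 (2021); arXiv:1810.03297.
- [DG1] V. Drinfeld and D. Gaitsgory, *On some finiteness questions for algebraic stacks*, Geom. Funct. Anal. 23 (2013).
- [DG2] V. Drinfeld and D. Gaitsgory, *On a theorem of Braden*, Transform. Groups 19 (2014).
- [GG] T. Gannon and V. Ginzburg, *Quantization of the universal centralizer and central D-modules*, arXiv:2409.18054.
- [Gi] V. Ginzburg, *Parabolic induction and the Harish-Chandra D-module*, Represent. Theory 26 (2022), 388–401; arXiv:2103.13594.
- [Gu1] S. Gunningham, *Generalized Springer theory for D-modules on a reductive Lie algebra*, Selecta Math. 24 (2018); corrected version arXiv:1510.02452v4.
- [Gu2] S. Gunningham, *A derived decomposition for equivariant D-modules*, arXiv:1705.04297.
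- [Li] P. Li, *Derived categories of character sheaves*, arXiv:1803.04289.
- [LS] T. Levasseur and J. T. Stafford, *Invariant differential operators and an homomorphism of Harish-Chandra*, J. Amer. Math. Soc. 8 (1995); *The kernel of an homomorphism of Harish-Chandra*, Ann. Sci. École Norm. Sup. 29 (1996).
- [Lu] G. Lusztig, *Intersection cohomology complexes on a reductive group*, Invent. Math. 75 (1984), 205–272.
- [St] R. Steinberg, *Endomorphisms of linear algebraic groups*, Mem. Amer. Math. Soc. 80 (1968).
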